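# A Bruns–Poincaré theorem for the incompressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all continuous polynomial first integrals, local or nonlocal, of the incompressible Euler equations on $\mathbb R^n$, on flat tori and on flat cylinders, for every $n\ge2$. They are exactly the polynomials in momentum, energy, and helicity ($n$ odd) or the enstrophy moments ($n$ even). We deduce the corresponding statements for analytic first integrals and, on tori, for rational and algebraic ones.

## 1. Results

Let $M=\mathbb R^n/\Gamma$, where $n\ge 2$ and $\Gamma$ is any discrete subgroup, possibly trivial. Let $V$ be the space of real divergence-free fields in $H^\infty(M)=\bigcap_\sigma H^\sigma(M)$, and let $\mathbb P$ be the Leray projector. The Euler equations are $u_t=-\mathbb P(u\cdot\nabla u)$.

A *continuous polynomial* $F$ on $V$ is a finite sum of terms $F_m(u,\dots,u)$, where $F_m$ is $m$-linear and bounded in some $H^\sigma$ norm. This includes multiple integrals
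$$\int_{M^m}T(x_1,\dots,x_m)\big[u(x_1),\dots,u(x_m)\big]\,dx_1\cdots dx_m$$
with distribution kernels, and on a torus the kernel is completely arbitrary. We assume no locality and no translation or rotation invariance. We call $F$ a *first integral* if
$$\dot F(u):=-dF(u)[\mathbb P(u\cdot\nabla u)]=0\qquad\text{for all }u\in V.$$

Identify vector fields with 1-forms and put $\omega=du$. The *basic integrals* are the following classical conserved quantities [3, 7]:

- the energy $E=\int|u|^2$;
- if $M$ is compact, the momenta $J_a=\int u_a$, $1\le a\le n$;
- if $n=2h+1$, the helicity $H=\int u\wedge\omega^h$;
- if $n=2h$, the enstrophy moments $C_j=\int f^j$, $j\ge2$, where $\omega^h=f\,\mathrm{vol}$.

On $\mathbb R^n$, impulse and angular momentum are not $H^\sigma$-continuous, so they do not appear.

**Theorem.** *Every continuous polynomial first integral is a polynomial in the basic integrals, in a unique way.*

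Thus the algebra of such integrals is $\mathbb R[E,H]$ on $\mathbb R^3$, and $\mathbb R[J_1,J_2,J_3,E,H]$ on $\mathbb T^3$.

**Corollary A.** *Let $F$ be a first integral that is $C^\infty$ near $0$ in the divergence-free fields of class $H^\sigma$. Then every term of its Taylor series at $0$ is a polynomial in the basic integrals. If $F$ is analytic at $0$, then $F(u)$ is a function of the basic integrals for $u\in V$ near $0$.*

**Corollary B.** *Let $M$ be a torus. A first integral that is a quotient of continuous polynomials is a rational function of the basic integrals. A first integral that is algebraic over the field of such quotients is an algebraic function of the basic integrals.*

These are analogues of the theorems of Poincaré and Bruns on the three-body problem.

### Previous work

Whether the Euler equations have conserved quantities beyond the classical ones is a long-standing question [10, 12]. The strongest known results treat two special classes.

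*Local conservation laws.* For $n=3$, Serre [11] classified densities depending on $u$ and $\nabla u$. Cheviakov and Oberlack [4] classified multipliers through second order. Shevyakov [13] recently classified smooth local conservation laws of every finite order for $n=3$. These results concern single integrals of densities that depend on finitely many derivatives at one point.

*Casimirs.* Enciso, Peralta-Salas and Torres de Lizaur [5], extending work of Kudryavtseva, proved that on a closed 3-manifold every regular functional of the vorticity invariant under *all* volume-preserving diffeomorphisms is a function of helicity. Khesin, Peralta-Salas and Yang [9] treated the smooth category. As stressed in [5], this hypothesis is much stronger than conservation by the Euler flow, and the result does not exclude other integrals of motion.

Our theorem assumes neither locality nor diffeomorphism invariance, and it holds in every dimension. I know of no earlier classification of nonlocal first integrals of arbitrary degree. The theorem does not contain [13], which allows non-polynomial densities and explicit time dependence. We do not treat curved manifolds or boundaries.

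Some hypothesis such as analyticity is necessary. Discontinuous extra integrals were constructed in [8], and here is a smooth one on $\mathbb R^3/2\pi\mathbb Z^3$. Let $\chi\ge0$ be smooth, vanish near $0$, and satisfy $\chi(2^{-1/2})>0$. Then
$$\Phi(u)=\sum_{x:\ \operatorname{curl}u(x)=0}\chi\big(\det\nabla\operatorname{curl}u(x)\big)$$
is smooth on $V$, and it is conserved because vorticity is transported. It is positive on $(\sin z+\cos y,\ \sin x+\cos z,\ \sin y+\cos x)$ and zero on $\sqrt3(\sin z,\cos z,0)$. These two fields have the same $J$, $E$ and $H$.

### Method

Like Anco, Dar and Tufail [1], we write conservation as a linear determining equation, split it with respect to variables that can be varied freely, and identify densities with the Euler operator. A nonlocal kernel has no jet variables. We split instead with respect to the positions and complex momenta of its arguments.

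Section 4 uses this splitting to reduce the problem to an equation for rational functions. Sections 2 and 3 solve that equation.

Encoding densities by symbols goes back to Gel'fand and Dikii [6]. Functional equations for kernels of extra integrals were used by Zakharov and Schulman [14]. The use of soft limits and residues is borrowed from the theory of scattering amplitudes. Complex null covectors also play a central role in [13].

## 2. Symbols

### Waves and the operator $D$

The dot product on $\mathbb C^n$ is bilinear, and $|k|^2=k\cdot k$. A vector $k\ne0$ is *null* if $|k|^2=0$. "Generic" means outside a proper algebraic subset.

A *wave* $w=(k,\alpha)\in\mathbb C^n\times\mathbb C^n$ stands for the 1-form $\alpha e^{k\cdot x}$. It has *momentum* $k$, *amplitude* $\alpha$, and *velocity* $u=\alpha-k(k\cdot\alpha)/|k|^2$. Two waves with momentum $k$ are *equivalent* if their amplitudes differ by a multiple of $k$.

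The *merge* of two waves is the wave representing $i_ud\alpha'+i_{u'}d\alpha$:
$$w\circ w'=\big(k+k',\ (u\cdot k')\alpha'-(u\cdot\alpha')k'+(u'\cdot k)\alpha-(u'\cdot\alpha)k\big).\tag{2.1}$$
It depends only on the equivalence classes. Its only denominators are $|k|^2$ and $|k'|^2$.

Put $X_{p,s}=\{k_1+\dots+k_s=p\}\subset(\mathbb C^n)^s$. A *symbol* $\tau\in\mathcal R_{p,s}$ is a symmetric function of $s$ waves that is multilinear in the amplitudes, rational on $X_{p,s}$, and unchanged by equivalence. Define $D:\mathcal R_{p,s}\to\mathcal R_{p,s+1}$ by
$$D\tau(w_1,\dots,w_{s+1})=\sum_{i<j}\tau(w_i\circ w_j,\ \text{the other waves}).$$

Each basic integral $I$ of degree $s$ has a symbol $\tau_I\in\mathcal R_{0,s}$. For $I\neq E$ it is the polynomial obtained by polarizing the density and substituting waves. For the energy it is $\tau_E=u_1\cdot u_2$, and (2.1) gives $D\tau_E=0$.

Let $\mathcal B_s$ be the span of the $\tau_I$ of degree $s$. We set $\mathcal B_1=\mathcal R_{0,1}$, the span of the momentum symbols, even when $M$ is not compact. For $s\ge3$, the elements of $\mathcal B_s$ are polynomials.

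### Nonzero total momentum

**Lemma 1.** *Let $|l|^2\ne0$ and $U\cdot l=0$. Let $w=(\kappa+\varepsilon l',\alpha)$, where either $|\kappa|^2\neq0$, or $\kappa$ is null and $\kappa\cdot l'\ne0$. As $\varepsilon\to0$, the wave $(\varepsilon l,U)\circ w$ is equivalent to a wave with amplitude*
$$(U\cdot\kappa)\alpha+(\kappa\cdot\alpha)\eta+O(\varepsilon\|\alpha\|).$$
*Here $\eta$ is independent of $\varepsilon$ and $\alpha$, and $\kappa\cdot\eta=0$. If $|\kappa|^2\ne0$, then $\eta=0$.*

*Proof.* Write $k=\kappa+\varepsilon l'$. Adding $(U\cdot\alpha)(k+\varepsilon l)$ to the amplitude in (2.1) gives
$$(U\cdot k)\alpha+\varepsilon\big[(U\cdot\alpha)l+(u\cdot l)U-(u\cdot U)l\big].$$
If $|\kappa|^2\ne0$, then $u=O(\|\alpha\|)$. Otherwise $\varepsilon u=-\kappa(\kappa\cdot\alpha)/(2\kappa\cdot l')+O(\varepsilon\|\alpha\|)$, and we take $\eta=[(\kappa\cdot U)l-(\kappa\cdot l)U]/(2\kappa\cdot l')$. ∎

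**Lemma 2.** *If $p\ne0$, then $D$ is injective on $\mathcal R_{p,s}$ for every $s\ge1$.*

*Proof.* Suppose $\tau\ne0$ and $D\tau=0$. For $0\le j\le s-1$, give $j$ of the waves momenta $\varepsilon l_i$ and call them *soft*. Give the other, *hard*, waves momenta within $O(\varepsilon)$ of a generic point of $X_{p,s-j}$. Expanding the numerator and denominator of $\tau$ in the soft momenta gives
$$\tau=\varepsilon^{v_j}(\tau_j+O(\varepsilon)),\qquad \tau_j\ne0.$$
The rational function $\tau_j$ depends on the $l_i$, the limiting hard momenta and the amplitudes. It is symmetric in the soft waves. By equivalence we may take soft amplitudes $U_i$ with $U_i\cdot l_i=0$.

Let $j$ be the largest index at which $v_j$ is minimal. Evaluate $D\tau$ on $j+1$ soft waves $z_0,\dots,z_j$ and $s-j$ hard waves.

Merging two soft waves produces an amplitude $O(\varepsilon)$, so these terms are $O(\varepsilon^{v_j+1})$. Merging two hard waves, which requires $s-j\ge2$, gives terms $O(\varepsilon^{v_{j+1}})=o(\varepsilon^{v_j})$. Only the soft–hard merges contribute at order $\varepsilon^{v_j}$.

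Unless $s-j=1$ and $p$ is null, all limiting hard momenta have nonzero square. They sum to $p$, so Lemma 1 gives
$$\sum_{i=0}^j(U_i\cdot p)\,\tau_j(z_0,\dots,\widehat{z_i},\dots,z_j;\ \text{hard})=0.\tag{2.2}$$

This forces $\tau_j=0$, as follows. Fix the hard waves and put $g=\tau_j/\prod_i(U_i\cdot p)$. By (2.2), the sum of $g$ over the $j$-subsets of any generic $(j+1)$-set vanishes. Take generic arguments $x_1,\dots,x_j,y_0,\dots,y_j$. Let $\sigma_a$ be the sum of $g$ over the $j$-subsets containing exactly $a$ of the $x$'s, with $\sigma_{-1}=0$. Summing the relation over the $(j+1)$-subsets containing exactly $a$ of the $x$'s gives
$$(a+1)\sigma_a+(j-a+1)\sigma_{a-1}=0.$$
Hence $g(x_1,\dots,x_j)=\sigma_j=0$.

Finally suppose there is one hard wave, with amplitude $\alpha$, and $p$ is null. Then (2.2) acquires the extra terms $(p\cdot\alpha)\tau_j(\dots;\eta_i)$, where $p\cdot\eta_i=0$. They are absent when $p\cdot\alpha=0$, so the preceding argument shows that $\tau_j$ vanishes for such $\alpha$. In particular it vanishes on each $\eta_i$. Thus (2.2) holds for all $\alpha$, and again $\tau_j=0$, a contradiction. ∎

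### Blocks

A *composition* $\mathbf s=(s_1,\dots,s_N)$ of $m$ is a list of positive integers with sum $m$. It divides $\{1,\dots,m\}$ into $N$ consecutive *blocks*. Let $\pi_{\mathbf s}:(\mathbb C^n)^m\to(\mathbb C^n)^N$ take the sum of the momenta in each block.

For an irreducible variety $Y\subset(\mathbb C^n)^N$ put $Y_{\mathbf s}=\pi_{\mathbf s}^{-1}(Y)$. This is the product of $Y$ with an affine space of dimension $n(m-N)$. We pull back functions from $Y$ to $Y_{\mathbf s}$ without comment.

Call a variety *$(i,j)$-invariant* if it is preserved by all the shifts $(k_i,k_j)\mapsto(k_i+l,k_j-l)$. Call it *primitive* if this holds for no $i\ne j$. Invariance defines an equivalence relation on the indices. Consequently:

- after a permutation of indices, every irreducible subvariety of $(\mathbb C^n)^m$ has the form $Y_{\mathbf s}$ with $Y$ primitive;
- if $Y$ is primitive, then $Y_{\mathbf t}$ is $(i,j)$-invariant only when $i$ and $j$ lie in the same block of $\mathbf t$.

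A *family of degree $m$ over $Y$* assigns a function $\rho_{\mathbf s}$ of $m$ waves to each composition $\mathbf s$ of $m$ into $N$ parts. Each $\rho_{\mathbf s}$ must be multilinear in the amplitudes, rational on $Y_{\mathbf s}$, unchanged by equivalence, and symmetric within each block. The family is *closed* if
$$\sum_{c:\ t_c\ge2}D_c\,\rho_{\mathbf t-\mathbf e_c}=0\quad\text{on }Y_{\mathbf t}\tag{2.3}$$
for every composition $\mathbf t$ of $m+1$ into $N$ parts. Here $D_c$ is $D$ acting in block $c$, and $\mathbf e_c$ is the $c$-th unit vector.

**Lemma 3.** *A closed family over an irreducible variety $Y\ne\{0\}$ vanishes.*

*Proof.* Restrict to the fibre over a generic $p\in Y$, and choose $c$ with $p_c\ne0$. If some $\rho_{\mathbf s}$ is nonzero, take one with $s_c$ maximal. Equation (2.3) for $\mathbf t=\mathbf s+\mathbf e_c$ then reads $D_c\rho_{\mathbf s}=0$. Fixing generic waves in the other blocks contradicts Lemma 2. ∎

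## 3. Total momentum zero

**Proposition 4.** *Let $s\ge2$ and $\tau\in\mathcal R_{0,s}$. If $D\tau$ is a polynomial, then $\tau\in\mathcal B_s$.*

*Proof.* Write $k_I=\sum_{i\in I}k_i$.

**Step 1. The poles of $\tau$ lie on the quadrics $|k_I|^2=0$, for nonempty proper subsets $I$.**

Write an irreducible polar divisor, after a permutation, as $Y_{\mathbf s}$. Here $N\ge2$ and $Y=\{R=0\}$ is a primitive hypersurface in $X_{0,N}$, with $R$ irreducible. Since $n\ge2$, we have $Y\ne\{0\}$.

Let $d\ge1$ be the largest pole order of $\tau$ along the divisors $Y_{\mathbf s}$, as $\mathbf s$ runs over the compositions of $s$ into $N$ parts. The restrictions $\rho_{\mathbf s}=(R^d\tau)|_{Y_{\mathbf s}}$ form a nonzero family over $Y$.

Suppose that no $|p_c|^2$ vanishes identically on $Y$. Then the coefficients in (2.1) are regular at generic points of every $Y_{\mathbf t}$. If $i$ and $j$ lie in different blocks of $\mathbf t$, then $\tau(k_i+k_j,\dots)$ is also regular there, because its polar divisors are $(i,j)$-invariant. Multiplying $D\tau$ by $R^d$ and restricting to $Y_{\mathbf t}$ therefore gives (2.3). This contradicts Lemma 3.

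So $Y$ is a component of some $\{|p_c|^2=0\}$, which proves the claim.

**Step 2. The residues.**

For null $K$ define $\ell_K\in\mathcal R_{K,1}$ by $\ell_K(K,\alpha)=K\cdot\alpha$. Also put
$$L_K(k,\alpha)=\big(k+K,\ (K\cdot k)\alpha-(K\cdot\alpha)k\big).$$
Up to equivalence, this is the Lie derivative along the field $Ke^{K\cdot x}$. Let $L_K$ act on symbols by $(L_K\sigma)(w_1,\dots)=\sum_i\sigma(\dots,L_Kw_i,\dots)$. From (2.1), the amplitudes satisfy
$$|k_1|^2\,(w_1\circ w)\big|_{k_1=K}=-\ell_K(w_1)\,L_Kw.\tag{3.1}$$

Fix an irreducible component $\mathcal N$ of the null cone. There are two if $n=2$, and one otherwise. Let $d\ge1$ be the least integer bounding the pole orders of $\tau$ along all the divisors
$$K:=k_1+\dots+k_t\in\mathcal N,\qquad1\le t\le s-1.$$
Let $r_t$ be the restriction of $|K|^{2d}\tau$ to the $t$-th divisor. For generic $K\in\mathcal N$ it is a symbol in two blocks, of sizes $t$ and $s-t$ and momenta $K$ and $-K$.

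Restrict $|K|^{2d}D\tau$ to the corresponding divisors for $s+1$ waves. As in Step 1, merges between the blocks contribute only through poles of (2.1). By (3.1),
$$D_2r_1=\begin{cases}\ell_K\otimes L_K\tau,&d=1,\\0,&d>1,\end{cases}\qquad\qquad D_1r_{t-1}+D_2r_t=0\quad(2\le t\le s-1).\tag{3.2}$$
If $d>1$, Lemma 2 gives $r_1=r_2=\dots=0$, contradicting the choice of $d$. So $d=1$, and all poles are at most simple.

By Lemma 2, an equation $D_2r=a\otimes b$ with $a\neq0$ implies $r=a\otimes\sigma$ with $D\sigma=b$. Also $D^j\ell_K\ne0$ for every $j$. Hence (3.2) gives, inductively,
$$r_t=(-1)^{t-1}D^{t-1}\ell_K\otimes\sigma_{s-t},\qquad D\sigma_{s-1}=L_K\tau,\qquad D\sigma_{j-1}=\sigma_j.$$
By symmetry of $\tau$, the function $r_{s-1}$ at $K$ is $r_1$ at $-K$ with its blocks exchanged. It therefore has the factor $\ell_{-K}$ in the last wave. So $\sigma_1=A(K)\ell_{-K}$ for a scalar $A(K)$, and
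$$r_t=(-1)^{t-1}A(K)\,D^{t-1}\ell_K\otimes D^{s-t-1}\ell_{-K},\qquad L_K\tau=A(K)\,D^{s-1}\ell_{-K}.\tag{3.3}$$
This holds for generic $K$ in each component of the null cone.

**Step 3. $A$ is constant if $s=2$, and zero if $s\ge3$.**

Take generic null vectors $K,K'$ with $K\cdot K'\ne0$, so that $|K+K'|^2\neq0$. For the symbols below, define the residue $\iota\sigma$ by
$$|k_1|^2\sigma\big|_{k_1=K'}=\ell_{K'}\otimes\iota\sigma.$$
The first formula of (3.3) gives $\iota\tau=A(K')D^{s-2}\ell_{-K'}$.

In $L_K\tau$ and in $D^j\ell_{-K}$, every denominator can be written as $|k_I|^2$ with $I$ a nonempty proper subset of the waves. On $\{k_1=K'\}$ only $|k_1|^2$ vanishes identically.

The term $\tau(L_Kw_1,w_2,\dots)$ has denominators $|k_I|^2$ with $1\notin I$, so it has no residue. Thus $\iota L_K\tau=L_K\iota\tau$. By (3.1),
$$\iota D^{j+1}\ell_{-K}=D\,\iota D^j\ell_{-K}-L_{K'}D^j\ell_{-K},$$
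where the first term on the right is absent for $j=0$. Applying $\iota$ to the second formula of (3.3) gives
$$A(K')\,L_KD^{s-2}\ell_{-K'}+A(K)\sum_{j=0}^{s-2}D^jL_{K'}D^{s-2-j}\ell_{-K}=0.\tag{3.4}$$

On a single wave $(-K-K',\alpha)$, direct calculation gives
$$L_K\ell_{-K'}=-L_{K'}\ell_{-K}=(K\cdot K')\,(K'-K)\cdot\alpha,\tag{3.5}$$
which is not identically zero. For $s=2$, (3.4) therefore says $A(K)=A(K')$, so $A$ is constant.

Now let $s\ge3$. Choose $l$ with $|l|^2$, $l\cdot K$ and $l\cdot K'$ all nonzero, and choose $U$ with $U\cdot l=0$. Evaluate (3.4) on $s-2$ copies of the soft wave $(\varepsilon l,U)$ and one hard wave $(-K-K'-(s-2)\varepsilon l,\alpha)$.

The expression $D^jL_{K'}D^{s-2-j}\ell_{-K}$ is a sum over the ways of making $j$ merges, applying $L_{K'}$ to one wave, making the remaining merges, and applying $\ell_{-K}$. Every wave entering a merge has momentum $b\varepsilon l$, $K'+b\varepsilon l$ or $-K-b\varepsilon l$ with $b\ge1$, or else $-K-K'+O(\varepsilon)$. So no denominator vanishes for small $\varepsilon\ne0$. There are three kinds of term.

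- *Two soft waves are merged.* The resulting amplitude is parallel to its momentum, so the term is zero.

- *$L_{K'}$ is applied to a soft wave.* The result has amplitude $\alpha'=O(\varepsilon)$ with $K'\cdot\alpha'=0$. By Lemma 1, after further soft merges we still have $\alpha'=O(\varepsilon)$ and $K'\cdot\alpha'=O(\varepsilon^2)$. Its velocity is therefore $O(\varepsilon)$. Its merge with the hard wave has amplitude $O(\varepsilon)$, and Lemma 1 preserves this bound under the remaining merges. The term tends to zero.

- *All operations act on the hard wave.* There are $(s-2)!$ such terms. Put $x=-U\cdot K$ and $y=-U\cdot K'$. By Lemma 1, each tends to $(x+y)^jx^{s-2-j}L_{K'}\ell_{-K}$.

The first term of (3.4) is treated in the same way, with $K,K'$ exchanged and $j=0$. Using (3.5), we obtain
$$A(K')\,y^{s-2}=A(K)\sum_{j=0}^{s-2}(x+y)^jx^{s-2-j}.$$
As $l$ varies, the allowed $U$ are dense in $\mathbb C^n$. Since $K$ and $K'$ are independent, this is an identity of polynomials in $x,y$. Setting $y=0$ gives $(s-1)A(K)=0$.

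For $\tau_E$ we have $r_1=\ell_K\otimes\ell_{-K}$, so $A=1$. Subtracting a multiple of $\tau_E$ when $s=2$, we may assume $A=0$ in all cases. By Step 1 and (3.3), $\tau$ then has no poles. So $\tau$ is a polynomial, and $L_K\tau=0$ for every null $K$.

**Step 4. Invariance under volume-preserving maps.**

Define $G$ by $\tau(w_1,\dots,w_s)=G(w_1,\dots,w_{s-1})\cdot\alpha_s$. It is the symbol of a vector field $G(\alpha)$ on $\mathbb R^n$, given by a homogeneous constant-coefficient differential polynomial in a 1-form $\alpha$. Up to the factor $s$, it is the Euler operator applied to a density with symbol $\tau$. It depends only on the germ of $\omega=d\alpha$.

Call $G$ *equivariant* under a vector field $Z$ if
$$dG(\alpha)[\mathcal L_Z\alpha]=[Z,G(\alpha)]\qquad\text{for all }\alpha.$$
This is a differential polynomial identity, so it can be tested on waves. For $Z=Ke^{K\cdot x}$, pairing it with a last wave turns it into exactly $L_K\tau=0$. Replacing $K$ by $tK$ and expanding in $t$ gives equivariance under $(K\cdot x)^jK$ for all $j\ge0$ and all null $K$.

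The complex polynomial fields under which $G$ is equivariant form a Lie algebra. The matrices $K\otimes K$ span the symmetric traceless matrices, and these generate $\mathfrak{sl}_n$. So the algebra is stable under $SL_n(\mathbb C)$. Up to scalars, this group is transitive on pairs of a nonzero covector $k$ and a nonzero vector $v$ with $k\cdot v=0$. Hence the algebra contains all the fields $(k\cdot x)^jv$ with $k\cdot v=0$.

These span the polynomial divergence-free fields. Indeed, the latter are sums of fields $(\partial_a\psi)\partial_b-(\partial_b\psi)\partial_a$, and powers of linear forms span the polynomials $\psi$.

Equivariance at a point involves only a finite jet of $Z$. So $G$ is equivariant under all smooth divergence-free fields, and commutes with their local flows. Each group of finite jets of volume-preserving germs fixing a point is connected, being an extension of $SL_n(\mathbb R)$ by a unipotent group. It is therefore generated by jets of such flows. Thus $G$ commutes with every local diffeomorphism preserving $\mathrm{vol}$. Taking real and imaginary parts, we may assume that $G$ is real.

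**Step 5. Identification of $G$.**

*Let $n=2h+1$.* Define $W$ by $i_W\mathrm{vol}=\omega^h$. Near a point where $\omega^h\ne0$, Darboux's theorem gives coordinates centred there with $\omega=\sum dx_i\wedge dy_i$. Changing the remaining coordinate $z$ makes $\mathrm{vol}$ standard too.

The symmetry $(x,y,z)\mapsto(-x,-y,z)$ shows that $G=cW$ at the point. All these germs are equivalent, so $c$ is a universal constant. By density, $G=cW$ identically. The variational derivative of $H$ is a nonzero multiple of $W$, so $\tau\in\mathcal B_s$.

*Let $n=2h$.* Define $W$ by $i_W\mathrm{vol}=df\wedge\omega^{h-1}$. Near a point where $f=f_0\ne0$ and $df\ne0$, there are Darboux coordinates centred there with $x_1=f-f_0$. This is the usual construction of Darboux coordinates from a prescribed first coordinate [2, §43]. Since $\mathrm{vol}=\omega^h/f$, any two such germs with the same $f_0$ are equivalent.

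The shear $y_1\mapsto y_1+x_1$ preserves $\omega$ and $\mathrm{vol}$. So does reversing the signs of all $x_i,y_i$ with $i\ge2$. Hence $G$ is parallel to $\partial_{y_1}$ at the point, as is $W\neq0$. Thus $G=c(f)W$ for a universal function $c$.

Now evaluate on $\omega=(t+x_1)dx_1\wedge dy_1+\sum_{i\ge2}dx_i\wedge dy_i$ in Cartesian coordinates. Here $f(0)=h!\,t$, the field $W$ is independent of $t$, and $G$ is polynomial in $t$. So $c$ is a polynomial, and by homogeneity a monomial. By density, $G$ is a multiple of $f^{j-2}W$ for some $j\ge2$. The variational derivative of $C_j$ is a nonzero multiple of this field, so $\tau\in\mathcal B_s$. ∎

**Lemma 5.** *Every closed family over $Y=\{0\}$ satisfies $\rho_{\mathbf s}\in\mathcal B_{s_1}\otimes\dots\otimes\mathcal B_{s_N}$.*

*Proof.* Fix $c$. A *slice* of $\rho_{\mathbf s}$ is the symbol in block $c$ obtained by fixing generic waves in the other blocks. We show by descending induction on $s_c$ that slices lie in $\mathcal B_{s_c}$.

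For $s_c=1$ there is nothing to prove. For $s_c\ge2$, use (2.3) with $\mathbf t=\mathbf s+\mathbf e_c$. It expresses $D$ of a slice as a linear combination, possibly empty, of slices of size $s_c+1$. By induction these are polynomials, so Proposition 4 applies.

Since this holds for every $c$, and the spaces $\mathcal B_s$ are finite-dimensional, the lemma follows. ∎

## 4. Proof of the Theorem

### The determining equation

The map $F\mapsto\dot F$ raises degrees by one, so we may assume that $F$ is homogeneous of degree $m\ge1$. Let $F_m$ be its symmetric multilinear form, complexified. Define the *kernel*
$$T(\alpha_1,\dots,\alpha_m)=F_m(\mathbb P\alpha_1,\dots,\mathbb P\alpha_m),\qquad\alpha_i\in H^\infty(M;\mathbb C^n).$$
It is symmetric, bounded in some $H^\sigma$ norm, and vanishes if an argument is a gradient. By the Schwartz kernel theorem it is a tensor-valued distribution of finite order on $M^m$.

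Polynomials in $k_1,\dots,k_m\in\mathbb C^n$ act on such distributions, with $k_i$ differentiating the $i$-th test function. Let $Z(T)\subset(\mathbb C^n)^m$ be the common zero set of the scalar polynomials that annihilate $T$. By the Nullstellensatz, a polynomial vanishing on $Z(T)$ has a power that annihilates $T$. In particular, $Z(T)$ is empty only if $T=0$.

For $i<j$, let $\mu_{ij}:(\mathbb C^n)^{m+1}\to(\mathbb C^n)^m$ replace $k_i$ by $k_i+k_j$ and delete $k_j$. Let $\mu_{ij}^*T$ be the distribution on $M^{m+1}$ obtained, component by component, by inserting the product of the $i$-th and $j$-th test functions in slot $i$. It is supported on $\{x_i=x_j\}$. The Leibniz rule gives $(q\circ\mu_{ij})\mu_{ij}^*T=\mu_{ij}^*(qT)$.

Since $\mathbb P(u\cdot\nabla u)=\mathbb P(i_udu)$, polarizing $\dot F=0$ gives
$$\sum_{i<j}T_{ij}=0,\qquad T_{ij}=T\big(i_{\mathbb P\alpha_i}d\alpha_j+i_{\mathbb P\alpha_j}d\alpha_i,\ \text{the other arguments}\big).\tag{4.1}$$

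Let $b_{ij}(k)$ be the rational linear map on tensors that substitutes the amplitude of $w_i\circ w_j$ in slot $i$. The projector $\mathbb P$ commutes with derivatives, and $\Delta\mathbb P=\Delta-\nabla\operatorname{div}$. Therefore
$$qT=0\ \Rightarrow\ (q\circ\mu_{ij})T_{ij}=0,\qquad|k_i|^2|k_j|^2\,T_{ij}=\big(|k_i|^2|k_j|^2b_{ij}\big)\mu_{ij}^*T.\tag{4.2}$$

### Splitting with respect to momenta

Assume $T\ne0$, and choose an irreducible component of $Z(T)$ of maximal dimension. By symmetry we may write it as $Y_{\mathbf s^0}$, with $Y\subset(\mathbb C^n)^N$ primitive. Let $\mathfrak p$ be the ideal of $Y$.

Below, $\mathbf s$ and $\mathbf t$ run over the compositions of $m$ and $m+1$ into $N$ parts. Call a polynomial *admissible* if it does not vanish identically on the relevant $Y_{\mathbf s}$ or $Y_{\mathbf t}$. Products of admissible polynomials are admissible. In particular, every admissible polynomial has an admissible multiple that is symmetric within blocks.

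All the $Y_{\mathbf s}$ have the same dimension. So no component of $Z(T)$ other than $Y_{\mathbf s}$ itself can contain $Y_{\mathbf s}$. By the Nullstellensatz, there are admissible $R_{\mathbf s}$ and an integer $e\ge0$ with
$$\mathfrak p^{e+1}R_{\mathbf s}T=0\qquad\text{for all }\mathbf s.$$

Choose $e$ minimal. Then there is $g\in\mathfrak p^e$ such that, for some $\mathbf s$, no admissible polynomial annihilates $gT$. For $e>0$ this follows from minimality and finite generation of $\mathfrak p^e$. For $e=0$ we take $g=1$ and $\mathbf s=\mathbf s^0$.

If $Y=\{0\}$, then $e=0$. To see this, translate the test functions of each block by a common vector. The value of $R_{\mathbf s}T$ is a polynomial in these $N$ vectors, since its derivatives of order $e+1$ vanish. It is bounded, because translations preserve Sobolev norms. So it is constant, which means $\mathfrak pR_{\mathbf s}T=0$.

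Put $S_{\mathbf s}=gR_{\mathbf s}T$, so that $\mathfrak pS_{\mathbf s}=0$. We will repeatedly replace the $R_{\mathbf s}$ by admissible multiples, always symmetric within blocks. **No such replacement can make all the $S_{\mathbf s}$ vanish.**

Suppose $i$ and $j$ lie in different blocks of $\mathbf t$. The components of $\mu_{ij}^{-1}Z(T)$ are $(i,j)$-invariant and have dimension at most $\dim Y_{\mathbf t}$. None of them can contain $Y_{\mathbf t}$, since $Y$ is primitive. By (4.2), an admissible polynomial annihilates $T_{ij}$.

If instead $i$ and $j$ lie in the same block $c$, then $|k_i|^2|k_j|^2$ and $R_{\mathbf t-\mathbf e_c}\circ\mu_{ij}$ are admissible. Also $\mu_{ij}$ preserves the block sums, and hence $g$.

Multiply (4.1) by $gQ_{\mathbf t}$, where $Q_{\mathbf t}$ is the product of all the admissible polynomials just listed. We obtain
$$\sum_c\ \sum_{i<j\text{ in block }c}\frac{Q_{\mathbf t}\,b_{ij}}{R_{\mathbf t-\mathbf e_c}\circ\mu_{ij}}\ \mu_{ij}^*S_{\mathbf t-\mathbf e_c}=0.\tag{4.3}$$
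The displayed coefficients are polynomials, so they act as *differential* operators. An identity of this form holds for every allowed choice of the $R_{\mathbf s}$.

### Splitting with respect to positions

Given $\mathbf s$ and $x\in M^m$, a *cluster* of $x$ is a maximal set of indices in one block whose positions coincide. Every point has between $N$ and $m$ clusters.

**Lemma 6.** *Let $\nu\ge N$, and suppose that each $S_{\mathbf s}$ is supported on points with at most $\nu$ clusters. If $\nu>N$ or $Y\ne\{0\}$, then after replacing the $R_{\mathbf s}$ by admissible multiples, the same holds with $\nu-1$.*

*Proof.* Fix a composition $\mathbf q$ of $\nu$ into $N$ parts, recording the number of clusters in each block. Put $Y'=Y_{\mathbf q}\subset(\mathbb C^n)^\nu$. By hypothesis $Y'\ne\{0\}$.

Let $\Omega\subset M^\nu$ be the open set where positions in the same block of $\mathbf q$ are distinct. Let $\mathcal D$ be the space of distributions on $\Omega$ annihilated by the ideal of $Y'$. It is a module over the integral domain $\mathbb C[Y']$.

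Let $\mathbf r$ be a composition of $m$ into $\nu$ parts, recording the cluster sizes. Grouping its parts according to $\mathbf q$ gives a composition $\mathbf s$, and $Y_{\mathbf s}=Y'_{\mathbf r}$. Let $O_{\mathbf r}\subset M^m$ be the open set where $x_i\ne x_j$ whenever $i,j$ lie in the same block of $\mathbf s$ but in different parts of $\mathbf r$.

In $O_{\mathbf r}$, the distribution $S_{\mathbf s}$ is supported on the diagonal copy of $\Omega$ on which positions coincide within each part of $\mathbf r$. By Schwartz's structure theorem, a finite-order distribution supported on a coordinate submanifold is uniquely a finite sum of transversal derivatives of distributions on that submanifold. Thus
$$S_{\mathbf s}|_{O_{\mathbf r}}=\sum_\beta(k')^\beta f_{\mathbf r,\beta},$$
where $k'$ lists all but one of the momenta in each part of $\mathbf r$. The sum of the momenta in a part acts on $f_{\mathbf r,\beta}$ by differentiation along $\Omega$. By uniqueness and $\mathfrak pS_{\mathbf s}=0$, the tensor components of $f_{\mathbf r,\beta}$ lie in $\mathcal D$.

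Let $\varphi:\mathcal D\to\mathbb C(Y')$ be any $\mathbb C[Y']$-linear map into the field of fractions. Put
$$\rho_{\mathbf r}=R_{\mathbf s}^{-1}\sum_\beta(k')^\beta\varphi(f_{\mathbf r,\beta}).$$
The map $\varphi$ preserves linear relations with polynomial coefficients. Symmetry within parts and vanishing on gradients are such relations. So $(\rho_{\mathbf r})$ is a family over $Y'$.

This family is closed. Let $\mathbf r'$ be a composition of $m+1$ into $\nu$ parts, let $\mathbf t$ be its grouping by $\mathbf q$, and restrict (4.3) to $O_{\mathbf r'}$. Terms with $i,j$ in different parts of $\mathbf r'$ vanish there, because they are supported on $\{x_i=x_j\}$. A term with $i,j$ in part $a$ involves only the expansion for $\mathbf r'-\mathbf e_a$, with $(k')^\beta$ replaced by $(k')^\beta\circ\mu_{ij}$. Applying $\varphi$ and dividing by $Q_{\mathbf t}$ gives $\sum_aD_a\rho_{\mathbf r'-\mathbf e_a}=0$.

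By Lemma 3, $\varphi(f_{\mathbf r,\beta})=0$ for every $\varphi$. So the components of $f_{\mathbf r,\beta}$ vanish in the vector space $\mathcal D\otimes_{\mathbb C[Y']}\mathbb C(Y')$; that is, they are torsion elements. There are finitely many of them, so one nonzero element of $\mathbb C[Y']$ annihilates them all. It gives an admissible polynomial annihilating $S_{\mathbf s}$ on $O_{\mathbf r}$.

Up to permutation within blocks, every point with exactly $\nu$ clusters lies in one of the finitely many sets $O_{\mathbf r}$, for some $\mathbf q$. Multiply $R_{\mathbf s}$ by all the resulting polynomials and their permutations within blocks. ∎

Apply Lemma 6 repeatedly, starting from $\nu=m$. If $Y\ne\{0\}$, we reach $\nu=N-1$. Then all the $S_{\mathbf s}$ vanish, which is impossible. Hence $Y=\{0\}$ and $g=1$, and we reach $\nu=N$.

For $\nu=N$, in the notation of the last proof, $\Omega=M^N$ and $\mathcal D$ consists of the constants. Define
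$$\delta_{\mathbf s}(\phi_1,\dots,\phi_m)=\prod_{c=1}^N\int_M\ \prod_{i\text{ in block }c}\phi_i.$$
We have shown that
$$R_{\mathbf s}T=(R_{\mathbf s}\rho_{\mathbf s})\,\delta_{\mathbf s},\tag{4.4}$$
where $\rho_{\mathbf s}$ is rational on $Y_{\mathbf s}$ and $R_{\mathbf s}\rho_{\mathbf s}$ is a polynomial.

The annihilator of $\delta_{\mathbf s}$ is exactly the ideal of $Y_{\mathbf s}$. So $\rho_{\mathbf s}$ does not depend on the choice of $R_{\mathbf s}$, and we call it the *symbol of $T$ along $\mathbf s$*. Since $T$ is symmetric, these symbols are compatible with permutations of the blocks.

The closedness argument in Lemma 6, with $\varphi$ the identity of $\mathbb C$, shows that $(\rho_{\mathbf s})$ is closed. By Lemma 5,
$$\rho_{\mathbf s}\in\mathcal B_{s_1}\otimes\dots\otimes\mathcal B_{s_N}.$$

If $M$ is not compact and some $s_c=1$, then $\rho_{\mathbf s}=0$. Indeed, the left side of (4.4) is Sobolev-bounded in that slot, while $\phi\mapsto\int\phi$ is not.

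### Conclusion

The kernel of a product $I_1\cdots I_{N'}$ of basic integrals is the symmetrization of the tensor product of their kernels. Each term belongs to a partition of the indices into $N'$ parts, and is annihilated by the momentum sum over each part.

Suppose $N'\ge N$ and this partition is not the block partition of $\mathbf s$. Then some part is not a union of blocks, so an admissible polynomial annihilates the term. Hence the symbol of the product along $\mathbf s$ is zero if $N'>N$. If $N'=N$, it is
$$\frac{s_1!\cdots s_N!}{m!}\sum_\pi\tau_{I_{\pi(1)}}\otimes\dots\otimes\tau_{I_{\pi(N)}},\tag{4.5}$$
summed over the permutations $\pi$ with $\deg I_{\pi(c)}=s_c$ for all $c$.

The $\tau_I$ of each degree are linearly independent. So, as $I_1\cdots I_N$ runs over the monomials of degree $m$ in $u$, the families (4.5) form a basis of the permutation-compatible families with values in $\bigotimes_c\mathcal B_{s_c}$. For noncompact $M$ we restrict here to families that vanish whenever some $s_c=1$.

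Thus some polynomial $F'$ in the basic integrals, a combination of monomials with $N$ factors, has a kernel $T'$ with the same symbols as $T$ along every $\mathbf s$. We allow complex coefficients and take real parts at the end.

The set $Z(T')$ lies in the union of the spaces $Y_{\mathbf s}$ and their permutations. The set $Z(T-T')\subset Z(T)\cup Z(T')$ contains none of these spaces. So every component of $Z(T-T')$ of dimension at least $\dim Z(T)$ is a component of $Z(T)$, and the component $Y_{\mathbf s^0}$ has disappeared.

Passing from $F$ to the first integral $F-F'$ therefore lowers either $\dim Z(T)$ or the number of components of that dimension. After finitely many steps $Z(T)$ is empty and $T=0$. So $F$ is a polynomial in the basic integrals.

For uniqueness, suppose there is a nontrivial polynomial relation among the basic integrals. We may take it homogeneous in $u$. Let $N$ be the least number of factors in its monomials. Taking symbols along compositions with $N$ parts contradicts the linear independence of the families (4.5). ∎

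## 5. Proofs of the corollaries

**Corollary A.** For $u\in V$ and small $\varepsilon$ we have $dF(\varepsilon u)[\mathbb P(u\cdot\nabla u)]=0$. Expanding in $\varepsilon$ shows that each homogeneous Taylor term of $F$ is a continuous polynomial first integral. Apply the Theorem, and in the analytic case sum the series. ∎

**Corollary B.** Let $R=F/G\neq0$ be a first integral, meaning $G\dot F=F\dot G$. Put $u_a=u(\cdot+a)$ and $X_aF(u)=dF(u)[a\cdot\nabla u]$. The derivation $X_a$ commutes with the time derivative. Write $u=U+v$, where $U$ is the mean of $u$. Then
$$\dot F=-X_UF-dF[\mathbb P(v\cdot\nabla v)].\tag{5.1}$$
The first term preserves the degree in $v$, and the second raises it by one.

*$R$ is translation invariant.* Expand $R(U+\varepsilon v)=\sum_j\varepsilon^jR_j$ as a Laurent series. By (5.1), its lowest term is annihilated by $X_U$. For trigonometric polynomials $v$, that term is meromorphic in the translation parameter, so it is invariant under translations in $\mathbb RU$. These $v$ are dense, and $\mathbb RU$ is dense in $M$ for a dense set of $U$. Clearing denominators and using continuity, we conclude that the lowest term of any nonzero rational first integral is translation invariant.

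Apply this to $X_aR$ with $a\in\Gamma$. If $X_aR\ne0$, its lowest term is some $X_aR_j\ne0$, and this is translation invariant. Then $t\mapsto R_j(u_{ta})$ is both affine and periodic, so $X_aR_j=0$, a contradiction. Since $\Gamma$ spans $\mathbb R^n$, we get $X_aR=0$ for all $a$.

*Reduction to lowest terms.* Fix $u_0$ at which the top-degree parts of $F$ and $G$ are nonzero. For a finite-dimensional subspace $W\ni u_0$, let $g_W=\gcd(F|_W,G|_W)$, normalized so that its top-degree part equals $1$ at $u_0$. If $W\subset W'$, then $g_{W'}|_W$ divides $g_W$ and has the same degree as $g_{W'}$.

Choose $W_0$ minimizing the degree. The $g_W$ with $W\supset W_0$ are then compatible, and define a polynomial on $V$ dividing $F$ and $G$.

Factors of a nonzero continuous polynomial are continuous. Indeed, one-variable polynomials of bounded degree satisfy $\sup|f_1|\,\sup|f_2|\le C\sup|f_1f_2|$ on $[0,1]$. Apply this along the radii of an $H^\sigma$ ball centred at a point where the product is nonzero. Each factor is then bounded on the ball, hence continuous. We may therefore assume that $F$ and $G$ are coprime on every $W\supset W_0$.

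*$F$ and $G$ are first integrals.* By coprimality, $G$ divides both $X_aG$ and $\dot G$. So $X_aG=cG$ with $c$ a real constant. For $a\in\Gamma$, periodicity forces $c=0$, so $G$ is translation invariant.

Also $\dot G=\lambda G$, where $\lambda$ is affine, continuous and translation invariant. Averaging over translations shows that $\lambda$ depends only on $U$. Since $X_UG=0$, comparing the terms of lowest degree in $v$ in (5.1) gives $\lambda=0$. Thus $\dot G=\dot F=0$, and the Theorem applies to both.

Finally, the time derivative extends uniquely to the algebraic closure of the field of quotients. If it annihilates an element, then it annihilates the coefficients of that element's monic minimal polynomial. These coefficients are rational first integrals, which proves the last assertion. ∎
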